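\documentclass[10pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\Mbar}{\overline{M}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hom}{Hom}

\title{Fano manifolds with large pseudoindex: covering families of lines}
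\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a Fano manifold of dimension $n$ and pseudoindex $\iota$, and let $\ell$ be the minimal anticanonical degree of a rational curve through a general point. We prove that $\ell=\iota$ or $\ell+\iota\leq n+1$. Hence $X$ has an unsplit covering family of rational curves if $\iota>\frac{n+1}{3}$. Together with the recent proof of the integral Hodge conjecture for one-cycles on rationally connected manifolds, the argument shows that every Fano manifold of index greater than $\frac{n+1}{3}$ is covered by lines. All these bounds are sharp.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}

Much of what is known about a Fano manifold $X$ comes from the rational curves of minimal degree through a general point, and these curves are most useful when they never degenerate. Three integers govern this question:
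\begin{itemize}
\item the \emph{index} $r_X$, the largest integer such that $-K_X=r_XA$ with $A$ a Cartier divisor;
\item the \emph{pseudoindex} $\iota_X$, the minimum of $-K_X\cdot C$ over all rational curves $C\subset X$;
\item the minimum $\ell_X$ of $-K_X\cdot C$ over the rational curves through a general point.
\end{itemize}
If $n=\dim X$, Mori's theorem \cite{Mor79} gives $r_X\leq\iota_X\leq\ell_X\leq n+1$. So $X$ has an unsplit covering family of rational curves if $\iota_X>\frac{n+1}{2}$. In the same way $X$ is covered by \emph{lines}, that is, by rational curves with $A\cdot C=1$, if $r_X>\frac{n+1}{2}$ (see \cite[V.1]{Kol96}). The characterisation of the projective space in \cite{CMS02} adds the case of equality.

It is an old problem to decide how far below half the dimension these statements remain true. The question came up in the work on the generalised Mukai conjecture. For $\iota_X\geq\frac{n+3}{3}$, Andreatta, Chierici and Occhetta \cite[Thm.7.2]{ACO04} obtained unsplit covering families under an assumption on the extremal contractions. Novelli and Occhetta \cite[Thm.4.2 and proof of Thm.4.5]{NO10} showed that in this range a minimal covering family is unsplit unless $X$ has Picard number one. Both arguments rest on numerically independent curves and set aside the case of Picard number one, where Mukai's inequality is obvious. In this paper we settle the problem, with no assumption on the Picard number, by means of the following inequality.

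\begin{theorem}\label{thm:main}
Let $X$ be a complex Fano manifold of dimension $n$. Then
\[
\ell_X=\iota_X\qquad\text{or}\qquad \ell_X+\iota_X\leq n+1.
\]
\end{theorem}

Equality occurs for every pair of positive integers $\iota<\ell$ (Example \ref{ex:linear}). The condition $\ell_X+\iota_X>n+1$ already appears in \cite[Thm.4.2]{NO10}, as one of a set of hypotheses that force the Picard number to be one.

\begin{corollary}\label{cor:unsplit}
Let $X$ be a Fano manifold of dimension $n$ with $\iota_X>\frac{n+1}{3}$. Then every covering family of rational curves of minimal anticanonical degree is unsplit.
\end{corollary}

Conversely, for all $n$ and all integers $1\leq\iota\leq\frac{n+1}{3}$ there is a Fano $n$-fold of pseudoindex $\iota$ with no unsplit covering family (Example \ref{ex:quadric}).

Theorem \ref{thm:main} also shows that a Fano manifold of index greater than $\frac{n+1}{3}$ is covered by lines as soon as it contains a single line. To remove this proviso we use that $H_2(X,\Z)$ is generated by rational curves, which was proved in the recent preprint \cite{HW26} (see also \cite{TX26}). The next statement is the only one in this paper that depends on that result.

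\begin{corollary}\label{cor:lines}
Let $X$ be a Fano manifold of dimension $n$. Then $\ell_X=r_X$ or $\ell_X+r_X\leq n+1$. In particular, if $r_X>\frac{n+1}{3}$, then there is a line through every point of $X$.
\end{corollary}

Again the bound is optimal: for each $r\geq1$ there is a Fano manifold of index $r$ and dimension $3r-1$ that is not covered by lines. Finally we obtain a version of the numerical characterisation of quadrics \cite{Miy04,DH17} in which the main hypothesis is made only at a general point.

\begin{corollary}\label{cor:quadric}
Let $X$ be a Fano manifold of dimension $n$ with $\ell_X\geq n$ and $\iota_X\geq2$. Then $X$ is a projective space or a quadric.
\end{corollary}

\subsection{Strategy of proof of Theorem \ref{thm:main}}

Write $\ell=\ell_X$ and $\iota=\iota_X$, and suppose that $\ell>\iota$ and $\ell+\iota\geq n+2$. We will show that the degree of every free rational curve is a multiple of $\ell$. Smoothing combs extends this to all rational curves, which contradicts $\iota<\ell$.

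A free curve of degree $e\geq n+2$ moves with two general points $x,z$ fixed, so it breaks. We would like it to break into exactly two free curves, so that we can argue by induction. Bend-and-break alone does not give this:
\begin{itemize}
\item the limit may contain non-free components, joining the free ones or hanging off them;
\item these components may be obstructed, so a boundary divisor of the family can parametrise curves with many nodes which cannot be smoothed one at a time.
\end{itemize}
For Fano threefolds, Beheshti, Lehmann, Riedl and Tanimoto \cite{BLRT22} overcame these problems in their Movable Bend-and-Break theorem. In arbitrary dimension, Jovinelly, Lehmann and Riedl \cite{JLR25} proved the optimal degree bound for a rational curve that breaks off. For our purpose one has to control the degree of the \emph{whole} complement of one component.

We achieve this by choosing the boundary divisor well. Let $S$ be the family of stable maps through $x$ and $z$. The cotangent line class at $z$ is represented by an effective boundary divisor, and some ample class is a combination of boundary divisors. Subtracting the largest possible multiple of the second from the first, as in the familiar threshold arguments of birational geometry, singles out a boundary divisor $D\subset S$ on which the cotangent line class is big (Proposition \ref{prop:divisor}). This class only depends on the component through $z$. Thus that component, with its nodes, determines a general member of $D$ up to finitely many choices, and a dimension count bounds the degree of everything else (Theorem \ref{thm:break}). No deformation theory of non-free curves is needed.

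It remains to exclude free curves of degree $\ell'$ with $\ell<\ell'\leq n+1$. For this we smooth the union of two curves of degrees $\ell$ and $\ell'$. The resulting family has two disjoint boundary divisors, according to which of the two curves passes through $x$, and the Hodge index theorem shows that this is impossible (Proposition \ref{prop:multiples}).

\section{Notation and basic facts}

All varieties are defined over the complex numbers and are irreducible. Our references are \cite{Kol96,Deb01} for rational curves, \cite{FP97} for stable maps and \cite{Laz04} for positivity. The symbol $\equiv$ denotes numerical equivalence of $\Q$-Cartier classes.

Throughout, $X$ is a Fano manifold of dimension $n$, and $\iota=\iota_X$, $\ell=\ell_X$. The \emph{degree} of a map from a curve to $X$ is the degree of the pull-back of $-K_X$. A \emph{free curve} is a non-constant morphism $f\colon\PP^1\to X$ such that $f^*T_X$ is nef; it need not be birational onto its image. We denote by
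\[
\Sigma\subset\Z_{>0}
\]
the set of degrees of free curves. Then $\ell=\min\Sigma$, and every non-constant morphism $\PP^1\to X$ has degree at least $\iota$. A \emph{family of rational curves} is an irreducible component of $\operatorname{RatCurves}^{\rm n}(X)$. It is \emph{covering} if its members pass through a general point, and \emph{unsplit} if it is proper.

For every $e>0$ we fix a closed subset $Y_e\subsetneq X$ which contains the image of every non-constant, non-free morphism $\PP^1\to X$ of degree at most $e$. It exists by \cite[II.3.10, II.3.11]{Kol96}, since these morphisms form a bounded family.

\begin{lemma}\label{lem:comb}
The set $\Sigma$ is closed under addition. The degree of every non-constant morphism $f\colon\PP^1\to X$ is a difference of two elements of $\Sigma$.
\end{lemma}

\begin{proof}
Two free curves can be deformed to free curves through a common general point, and their union then deforms to a free curve \cite[II.7.6]{Kol96}. This is the first statement.

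Choose a point $x_0$ outside the union of the $Y_e$. As $X$ is rationally connected, every point of $f(\PP^1)$ is joined to $x_0$ by a free curve \cite[IV.3.9]{Kol96}. Form a comb with handle $f$ and such curves as teeth. If there are enough teeth, some subcomb with at least one tooth is smoothable \cite[II.7.9]{Kol96}. Let $e$ be its degree. Its image is not contained in $Y_e$, so the same holds for a general member of the smoothing, which is therefore free. Thus both $e$ and $e-\deg f$ lie in $\Sigma$.
\end{proof}

We denote by $\Mbar_{0,k}(X,e)$ the projective coarse moduli space of $k$-pointed stable maps of genus zero and degree $e$. Let $g\colon(C,p_1,p_2)\to X$ be a two-pointed stable map. A node of $C$ cuts it into two connected curves, the \emph{sides} of the node. The node is \emph{separating} if $p_1$ and $p_2$ lie on different sides.

\begin{lemma}\label{lem:side}
Let $g\colon(C,p_1,p_2)\to X$ be a stable map of genus zero and degree at most $e$. Let $C'$ be a side of a node, containing at most one marked point. Then $C'$ has positive degree. If $g(C')\not\subset Y_e$, then some irreducible component of $C'$ is a free curve.
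\end{lemma}

\begin{proof}
The tree $C'$ has a component which carries only one node of $C$. This component has at most two special points, so it is not contracted. Since $C'$ is connected, $g(C')$ is the union of the images of the non-contracted components. If one of these images is not contained in $Y_e$, the component is free.
\end{proof}

Let $\psi_i$ be the class of the cotangent line at the $i$-th marked point; it is a $\Q$-Cartier class on $\Mbar_{0,k}(X,e)$. The \emph{type} $\tau$ of a stable map is its dual tree, together with the distribution of the marked points and the degrees $e_v$ of the components. Let $k_v$ be the number of special points on the component $v$, and let
\[
\Mbar_\tau\subset\prod_v\Mbar_{0,k_v}(X,e_v)
\]
be the closed subset where, for each edge, the two corresponding points have the same image in $X$. The gluing morphism
\begin{equation}\label{eq:gluing}
\Mbar_\tau\longrightarrow\Mbar_{0,k}(X,e)
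\end{equation}
is finite, and its image contains all stable maps of type $\tau$. The pull-back of $\psi_i$ under \eqref{eq:gluing} is the pull-back of the corresponding class on the factor which carries the $i$-th marked point.

\section{Divisors on spaces of two-pointed stable maps}

\subsection{Boundary divisors}

Embed $X\subset\PP^N$, with $N\geq2$, by a very ample multiple $-mK_X$. Fix $e>0$ and set $d=me$. There is a finite morphism
\[
\Mbar_{0,2}(X,e)\longrightarrow\Mbar_{0,2}(\PP^N,d),
\]
where $d$ is the usual degree in $\PP^N$. The target is a normal projective variety with quotient singularities. We identify its $\Q$-divisors with those of the smooth moduli stack.

\begin{notation}
On $\Mbar_{0,2}(\PP^N,d)$ we consider the following classes.
\begin{itemize}
\item For $1\leq j\leq d-1$, the divisor $\Delta_j$ of maps with a separating node whose side containing $p_1$ has degree $j$.
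\item For $1\leq j\leq d$, the divisor $\Delta'_j$ of maps with a node one of whose sides is unmarked and has degree $j$.
\item The pull-backs $\sL_1,\sL_2$ of the hyperplane class by the two evaluation maps.
\item The class $\sH$ of the divisor of maps which meet a fixed linear space of codimension two. It is nef, because the linear space can be moved.
\end{itemize}
The $\Delta_j$ and $\Delta'_j$ are the components of the boundary. We keep the same symbols for pull-backs of these classes.
\end{notation}

By \cite[Lemma 1.1.1]{Pan99} these classes generate $\Pic(\Mbar_{0,2}(\PP^N,d))\otimes\Q$. The following relations are due to Pandharipande \cite{Pan99} and to Lee and Pandharipande \cite[Thm.1]{LP04}. We recall the computation.

\begin{lemma}\label{lem:relations}
On $\Mbar_{0,2}(\PP^N,d)$ we have
\begin{align}
d\,\psi_2&\equiv\sL_1-\sL_2+\sum_j j\,\Delta_j,\label{eq:psi}\\
\sH&\equiv d(\sL_1+\sL_2)+\sum_j j(d-j)\Delta_j-\sum_j j^2\Delta'_j.\label{eq:H}
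\end{align}
\end{lemma}

\begin{proof}
We work on the stack, and remove the codimension two locus of curves with more than one node. Let $\pi\colon\sC\to\Mbar$ be the universal curve, with sections $\sigma_1,\sigma_2$, and let $h$ be the pull-back of the hyperplane class to $\sC$. Let $T_j$ and $T'_j$ be the divisors in $\sC$ formed, over $\Delta_j$ and $\Delta'_j$, by the components which do not contain $p_1$. The class
\[
G=h-d\,\sigma_1+\sum_j(d-j)T_j+\sum_j j\,T'_j
\]
has degree zero on every component of every fibre, so it is a pull-back by $\pi$. The equality $\sigma_1^*G=\sigma_2^*G$ reads
\[
\sL_1+d\,\psi_1=\sL_2+\sum_j(d-j)\Delta_j.
\]
Exchanging the marked points gives \eqref{eq:psi}. The equality $\pi_*(G^2)=0$ reads
\[
\sH-2d\,\sL_1-d^2\psi_1+\sum_j(d-j)^2\Delta_j+\sum_j j^2\Delta'_j=0.
\]
Eliminating $\psi_1$ from the last two equations gives \eqref{eq:H}.
\end{proof}

\subsection{A distinguished boundary divisor}

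\begin{proposition}\label{prop:divisor}
Let $S$ be a normal projective variety of positive dimension with a finite morphism $S\to\Mbar_{0,2}(X,e)$. Assume that both evaluation maps are constant on $S$, and that a general point of $S$ corresponds to a map with irreducible domain. Then there are a prime divisor $D\subset S$, an ample $\Q$-divisor $P$ and an effective $\Q$-Cartier divisor $E$ on $S$ such that
\begin{enumerate}
\item $\psi_2\equiv P+E$ and $D\not\subset\Supp E$;
\item every stable map parametrised by $D$ has a separating node.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $S$ is not mapped into the boundary, the $\Delta_j$ and $\Delta'_j$ pull back to effective $\Q$-Cartier divisors on $S$. The classes $\sL_1$ and $\sL_2$ vanish on $S$.

Let $P_0$ be an ample class on $\Mbar_{0,2}(\PP^N,d)$. For rational $\varepsilon>0$ the class $\sH+\varepsilon P_0$ is ample. Express $P_0$ in terms of the generators above and use \eqref{eq:H}. For small $\varepsilon$ we obtain an ample $\Q$-divisor on $S$ of the form
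\[
\Theta=\sum_j a_j\Delta_j-\sum_j b_j\Delta'_j,\qquad a_j\in\Q,\quad b_j\in\Q_{>0}.
\]
On the other hand, by \eqref{eq:psi} the class $\psi_2$ is represented on $S$ by the effective divisor
\[
\Psi=\frac1d\sum_j j\,\Delta_j .
\]

As $\Theta$ is ample and $\dim S>0$, the finite set $\mathcal{D}$ of prime divisors $F\subset S$ with $\ord_F\Theta>0$ is not empty. Since the $b_j$ are positive, every $F\in\mathcal{D}$ is contained in some $\Delta_j$, and so $\ord_F\Psi>0$. Choose $D\in\mathcal{D}$ for which
\[
c=\frac{\ord_D\Psi}{\ord_D\Theta}>0
\]
is minimal, and set $P=c\,\Theta$ and $E=\Psi-c\,\Theta$. If $F\in\mathcal{D}$, then $\ord_FE\geq0$ by minimality, with equality for $F=D$. If $F\notin\mathcal{D}$, then $\ord_FE\geq\ord_F\Psi\geq0$. This proves (1), and (2) holds because $D$ lies in some $\Delta_j$.
\end{proof}

\section{Degenerations of free curves}

\subsection{Free curves through two points}

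\begin{setup}\label{setup}
Let $e\in\Sigma$ with $e\geq n+2$. The free curves with two distinct marked points form an open subset of $\Mbar_{0,2}(X,e)$, along which the moduli stack is smooth of dimension $e+n-1$. Let $M$ be a connected component of this open set; it is irreducible. Let $V$ be the normalisation of its closure, and let
\[
V\stackrel{\varphi}{\longrightarrow}W\longrightarrow X\times X
\]
be the Stein factorisation of the evaluation map. We denote by $S$ a general fibre of $\varphi$, and by $(x,z)$ its image in $X\times X$.

The fibre $S$ is normal and connected, so it is a normal projective variety, and
\begin{equation}\label{eq:dimS}
\dim S\geq(e+n-1)-2n=e-n-1\geq1.
\end{equation}
A general point of $S$ lies over $M$, so Proposition \ref{prop:divisor} applies to $S$. Since the deformations of a free curve cover $X$, we have $x,z\notin Y_e$.
\end{setup}

\begin{remark}\label{rem:swap}
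The space of ordered pairs of distinct points of $\PP^1$ is connected. Hence the involution of $\Mbar_{0,2}(X,e)$ which exchanges the marked points preserves $M$. It induces involutions of $V$ and $W$ that commute with $\varphi$, and it exchanges $\Delta_j$ and $\Delta_{d-j}$.
\end{remark}

\subsection{The degree of the part that breaks off}

The next result holds on every Fano manifold.

\begin{theorem}\label{thm:break}
In the situation of Setup \ref{setup}, some stable map $g\colon(C,p_1,p_2)\to X$ parametrised by $S$ has the following property. Let $C_0$ be the irreducible component containing $p_2$, let $e_0\geq0$ be its degree, and let $s$ be the number of nodes of $C$ which lie on $C_0$ and are mapped to $X\setminus Y_e$. Then $p_1\notin C_0$ and
\[
e-e_0\leq n+s.
\]
\end{theorem}

\begin{proof}
Let $D$, $P$ and $E$ be given by Proposition \ref{prop:divisor}. We take for $g$ a general member of $D$. It has a separating node, so $p_1\notin C_0$. Let $\tau$ be its type and let $t$ be the total number of nodes on $C_0$.

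The gluing morphism \eqref{eq:gluing} is finite and its image contains the image of $D$. So there is a projective variety $D'$ with a finite surjective morphism $D'\to D$ and a compatible morphism $D'\to\Mbar_\tau$. Let
\[
\rho\colon D'\longrightarrow\Mbar_{0,1+t}(X,e_0)
\]
be the projection to the factor which carries $p_2$. It sends a general point of $D'$ to the map $g|_{C_0}$, marked by $p_2$ and the $t$ nodes.

\medskip
\textit{Step 1. The morphism $\rho$ is generically finite onto its image.} Otherwise a general point of $D'$ lies on an irreducible projective curve $\Gamma$ contracted by $\rho$. The class $\psi_2$ is a pull-back by $\rho$, so $\psi_2\cdot\Gamma=0$. But the image of $\Gamma$ in $D$ is a curve, and it is not contained in $\Supp E$. Hence
\[
\psi_2\cdot\Gamma=P\cdot\Gamma+E\cdot\Gamma>0,
\]
a contradiction.

\medskip
\textit{Step 2. We have $\dim\rho(D')\leq e_0-2+s$.} Suppose first that $e_0>0$. The map $g|_{C_0}$ sends $p_2$ to $z\notin Y_e$, so it is free. Free curves $f$ of degree $e_0$ with $f(0)=z$ form a smooth scheme of dimension $h^0(\PP^1,f^*T_X(-1))=e_0$. The two-dimensional group $\operatorname{Aut}(\PP^1,0)$ acts on it with finite stabilisers. Thus $(C_0,p_2,g|_{C_0})$ depends on at most $e_0-2$ parameters. Once it is fixed, the $t-s$ nodes mapped to $Y_e$ have only finitely many possible positions, since $g(C_0)\not\subset Y_e$. Each of the other $s$ nodes adds at most one parameter.

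Suppose now that $e_0=0$. Then $C_0$ is contracted to $z$, so $s=t\geq2$, and $\rho(D')$ has dimension at most $\dim\Mbar_{0,1+s}=s-2$.

\medskip
The two steps and \eqref{eq:dimS} give
\[
e-n-2\leq\dim D=\dim\rho(D')\leq e_0-2+s.\qedhere
\]
\end{proof}

\section{Degrees of rational curves}

In this section we work under the following numerical hypothesis.

\begin{assumption}\label{assumption}
The Fano manifold $X$ satisfies $\ell+\iota\geq n+2$ and $2\ell\geq n+3$.
\end{assumption}

\subsection{Free curves of large degree}

\begin{proposition}\label{prop:two}
Under Assumption \ref{assumption}, every $e\in\Sigma$ with $e\geq n+2$ is a sum of two elements of $\Sigma$.
\end{proposition}

\begin{proof}
Take $g$, $C_0$, $e_0$ and $s$ as in Theorem \ref{thm:break}. For each node on $C_0$, call the side which does not contain $C_0$ a \emph{branch}. The branches are disjoint, their total degree is $e-e_0$, and each of them contains at most one marked point. By Lemma \ref{lem:side}, a branch attached at a node mapped outside $Y_e$ has degree at least $\ell$. Therefore
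\[
s\ell\leq e-e_0\leq n+s,
\]
that is, $s(\ell-1)\leq n$. Since $2(\ell-1)\geq n+1$, we get $s\leq1$.

If $C_0$ were contracted, then all its nodes would be mapped to $z$, and stability would give $s\geq2$. So $e_0>0$. As $z\notin Y_e$, the component $C_0$ is free and $e_0\in\Sigma$. Moreover
\[
e-e_0\leq n+1<\ell+\iota.
\]
The branch containing $p_1$ passes through $x\notin Y_e$, so it has a free component. This component has degree at least $\ell$. Any further non-contracted component of a branch would add at least $\iota$ to $e-e_0$, so there is none. Hence $e-e_0\in\Sigma$.
\end{proof}

\subsection{Smoothing two free curves of different degrees}

\begin{proposition}\label{prop:multiples}
Under Assumption \ref{assumption}, every element of $\Sigma$ is a multiple of $\ell$.
\end{proposition}

\begin{proof}
Suppose not, and let $\ell'$ be the smallest element of $\Sigma$ which is not a multiple of $\ell$. By Proposition \ref{prop:two} we have
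\[
\ell<\ell'\leq n+1<2\ell.
\]
In particular $\ell$ is the only element of $\Sigma$ smaller than $\ell'$. Set $e=\ell+\ell'$. Then $e\in\Sigma$ by Lemma \ref{lem:comb}, and Assumption \ref{assumption} gives
\begin{equation}\label{eq:range}
n+4\leq e<2\ell+\iota.
\end{equation}
We use Setup \ref{setup} for this value of $e$. By \eqref{eq:dimS}, the variety $S$ has dimension $k\geq3$. Let $B_1$ and $B_2$ be the pull-backs to $S$ of $\Delta_{m\ell}$ and $\Delta_{m\ell'}$.

\medskip
\textbf{Claim 1.} \textit{A member of $S$ with a separating node has exactly two non-contracted components, one on each side of the node, and their degrees are $\ell$ and $\ell'$ in some order. The divisors $B_1$ and $B_2$ have disjoint supports, and}
\begin{equation}\label{eq:psiB}
e\,\psi_2\equiv\ell B_1+\ell'B_2.
\end{equation}

\textit{Proof of Claim 1.} The two sides pass through $x$ and $z$ respectively. By Lemma \ref{lem:side} each of them has a free component, and by \eqref{eq:range} there is no room for a third non-contracted component. The two degrees lie in $\Sigma$ and their sum is $e$. The smaller one is at most $e/2<\ell'$, so it equals $\ell$.

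If the curve has several separating nodes, then their sides containing $p_1$ are nested. So all these sides contain the same non-contracted component and have the same degree. This shows that $B_1$ and $B_2$ are disjoint. No other $\Delta_j$ meets $S$, so \eqref{eq:psiB} follows from \eqref{eq:psi}.

\medskip
\textbf{Claim 2.} \textit{Both $B_1$ and $B_2$ are non-zero.}

\smallskip
\textit{Proof of Claim 2.} By Proposition \ref{prop:divisor}(2) and Claim 1, a general fibre of $\varphi\colon V\to W$ meets $\Delta_{m\ell}$ or $\Delta_{m\ell'}$. Since $W$ is irreducible, the preimage in $V$ of one of these two divisors surjects onto $W$. By Remark \ref{rem:swap} so does the preimage of the other. Thus $S$ meets both of them.

\medskip
\textbf{Claim 3.} \textit{Both $B_1$ and $B_2$ are nef.}

\smallskip
\textit{Proof of Claim 3.} The divisor $B_1$ is effective, so it suffices to consider an irreducible curve $\Gamma\subset\Supp B_1$. By Claim 1 we have $B_2\cdot\Gamma=0$, and hence $\ell B_1\cdot\Gamma=e\,\psi_2\cdot\Gamma$.

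Let $\tau$ be the type with two vertices, one of degree $\ell$ carrying $p_1$ and one of degree $\ell'$ carrying $p_2$. After replacing $\Gamma$ by a finite cover we can lift it to $\Mbar_\tau$. The second factor gives a morphism
\[
\gamma\colon\Gamma\longrightarrow\Mbar_{0,2}(X,\ell'),
\]
where the first marked point is the node and the second is $p_2$. By Claim 1, every stable map in the image of $\gamma$ has a single non-contracted component. By Lemma \ref{lem:side} it has no separating node. So $\gamma(\Gamma)$ misses all the divisors $\Delta_j$ of $\Mbar_{0,2}(\PP^N,m\ell')$. The second evaluation map is constant, so \eqref{eq:psi} in degree $m\ell'$ gives
\[
m\ell'\,(\psi_2\cdot\Gamma)=\deg\gamma^*\sL_1\geq0.
\]
Thus $B_1\cdot\Gamma\geq0$. The proof for $B_2$ is the same, with $\ell$ and $\ell'$ exchanged.

\medskip
Now write $\psi_2\equiv P+E$ as in Proposition \ref{prop:divisor}. By Claims 2 and 3, for $i=1,2$ we have
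\[
B_i\cdot\psi_2\cdot P^{k-2}\geq B_i\cdot P^{k-1}>0.
\]
By Claim 1 we have $B_1\cdot B_2\cdot P^{k-2}=0$, so \eqref{eq:psiB} shows that $B_i^2\cdot P^{k-2}>0$ for $i=1,2$. This contradicts the Hodge index inequality \cite[Sect.1.6]{Laz04}
\[
(B_1\cdot B_2\cdot P^{k-2})^2\geq(B_1^2\cdot P^{k-2})\,(B_2^2\cdot P^{k-2}).\qedhere
\]
\end{proof}

\subsection{Conclusion}

Proposition \ref{prop:multiples} and Lemma \ref{lem:comb} together give the following statement.

\begin{theorem}\label{thm:divisible}
Let $X$ be a Fano manifold of dimension $n$ such that $\ell_X+\iota_X\geq n+2$ and $2\ell_X\geq n+3$. Then $\ell_X$ divides $-K_X\cdot C$ for every rational curve $C\subset X$.
\end{theorem}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $\ell>\iota$ and $\ell+\iota\geq n+2$. Then $2\ell\geq\ell+\iota+1\geq n+3$. By Theorem \ref{thm:divisible} the integer $\ell$ divides $\iota$, which is absurd.
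\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:unsplit}]
By Theorem \ref{thm:main} we have $\ell=\iota$ or $\ell\leq n+1-\iota$. In both cases $\ell<2\iota$. A reducible or non-reduced cycle with rational components has degree at least $2\iota$, so every family of rational curves of degree $\ell$ is unsplit.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:lines}]
Write $r=r_X$, and suppose that $\ell>r$ and $\ell+r\geq n+2$. Then $\ell+\iota\geq n+2$ and $2\ell\geq n+3$. By Theorem \ref{thm:divisible} the degree of every rational curve is a multiple of $\ell$.

We now use the following theorem of Hu and Wu \cite{HW26}: \emph{if $X$ is a rationally connected complex projective manifold, then $H_2(X,\Z)$ is generated by classes of rational curves.} (See also Tian and Xu \cite{TX26}, combined with \cite[Thm.1.3]{TZ14}.) It shows that $c_1(X)$ maps $H_2(X,\Z)$ into $\ell\Z$. A Fano manifold is simply connected and satisfies $H^1(X,\sO_X)=H^2(X,\sO_X)=0$, so
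\[
\Pic(X)\cong H^2(X,\Z)\cong\Hom(H_2(X,\Z),\Z).
\]
Hence $-K_X$ is divisible by $\ell$ in $\Pic(X)$, which contradicts $\ell>r$. This proves the first statement.

The integer $\ell$ is a multiple of $r$. If $3r>n+1$, then $\ell\geq2r$ is excluded by the first statement, so $\ell=r$. Thus $X$ has a covering family of lines. This family is unsplit, so its members pass through every point.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:quadric}]
We have $\ell+\iota\geq n+2$, so $\iota=\ell\geq n$ by Theorem \ref{thm:main}. By \cite{DH17}, a Fano $n$-fold of pseudoindex at least $n$ is a projective space or a quadric.
\end{proof}

We close with the examples which show that the bounds cannot be improved.

\begin{example}\label{ex:linear}
Let $1\leq\iota<\ell$ be integers and set $n=\ell+\iota-1$. Let $X$ be the blow-up of $\PP^n$ along a linear space of codimension $\iota+1$. Denote by $H$ the hyperplane class and by $F$ the exceptional divisor. Then
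\[
-K_X=\ell H+\iota(H-F).
\]
The classes $H$ and $H-F$ are base point free, and no curve has degree zero on both. So $X$ is Fano and every curve has degree at least $\iota$. Equality holds for the lines in the fibres of the blow-up. A curve through a general point has positive $H$-degree, and the lines which meet the centre have degree $\ell$. Thus $\iota_X=\iota$ and $\ell_X=\ell$, and $\ell_X+\iota_X=n+1$.
\end{example}

\begin{example}\label{ex:quadric}
Let $\iota\geq1$ and $n\geq3\iota-1$. Let $X$ be the blow-up of $\PP^n$ along a smooth quadric hypersurface $Q$ of a linear subspace $\PP^{n-\iota}$. For $(n,\iota)=(5,2)$ this is one of the fivefolds found by Chierici and Occhetta \cite[Thm.1.2]{CO06}. With $H$ and $F$ as before, the class $H'=2H-F$ is base point free and
\[
-K_X=(n+1-2\iota)H+\iota H',\qquad n+1-2\iota\geq\iota.
\]
As in the previous example, $X$ is a Fano manifold of pseudoindex $\iota$.

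The class $H'-H=H-F$ is effective. So a curve $C$ through a general point satisfies $H'\cdot C\geq H\cdot C\geq1$, and
\[
-K_X\cdot C\geq(n+1-\iota)\,H\cdot C.
\]
An unsplit family has degree at most $n+1$ by \cite[IV.2.6]{Kol96}. If it is covering, this forces $H\cdot C=1$. Its general members are then the strict transforms of the general lines of $\PP^n$, or of the general lines meeting a given component of $Q$. In both cases the lines specialise to a general secant line of $Q$. The strict transform of a secant line has $H'$-degree zero, so the limit cycle is reducible. Hence $X$ has no unsplit covering family.

If $n=3\iota-1$, then $-K_X=\iota(H+H')$. So $X$ has index $\frac{n+1}{3}$ and is not covered by lines.
\end{example}

\begin{remark}
These examples have Picard number at least two. We do not know whether there is a Fano manifold of Picard number one and index $\frac{n+1}{3}$ that is not covered by lines. Index $\frac n3$ is not sufficient even in Picard number one, as a smooth quartic threefold shows.
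\end{remark}

\end{document}
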